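\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.4cm]{geometry}

\newcommand{\Hbb}{\mathbb{H}}
\newcommand{\Mbb}{\mathbb{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Is}{I^{\#}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\begin{document}
\title{Instanton homology, $L$-spaces and gluing along tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be the union of two irreducible rational homology solid tori along their incompressible boundaries. We show that $Y$ is an instanton $L$-space if and only if every slope on the gluing torus is interior to the set of instanton $L$-space filling slopes of one of the two pieces. It follows that instanton and Heegaard Floer $L$-spaces coincide among graph manifolds, and that they coincide in general if they do so among hyperbolic manifolds.
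\end{abstract}
\maketitle

\section{Introduction}
A rational homology sphere $Y$ is a \emph{Heegaard Floer $L$-space} if $\widehat{\mathrm{HF}}(Y;\Z/2)$ has dimension $|H_1(Y)|$. It is an \emph{instanton $L$-space} if the framed instanton homology $\Is(Y;\C)$ has this dimension. In both theories this is the smallest possible value. The first class is conjecturally characterized by the non-orderability of $\pi_1(Y)$ \cite{BGW}, while the second is tied to the $SU(2)$ representations of $\pi_1(Y)$. A conjecture of Kronheimer and Mrowka \cite{KM} suggests that the two classes agree.

To understand either class, one needs to know how it behaves under the torus decomposition. For Heegaard Floer homology this is settled by the $L$-space gluing theorem, which was conjectured by Hanselman and proved by Hanselman, Rasmussen and Watson \cite{HRW}, following the partial results of \cite{RR,HRRW}. Their proof uses bordered Floer homology, and the corresponding question for instantons has remained open.

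\begin{quest}\label{que:1}
When is the union of two $3$-manifolds along an incompressible torus an instanton $L$-space?
\end{quest}

Several special cases are known. Alfieri, Baldwin, Dai and Sivek \cite{ABDS} identify $\Is$ with $\widehat{\mathrm{HF}}$ for Seifert fibered rational homology spheres and boundaries of almost-rational plumbings. Motivated by \cite{LPZ}, Baldwin and Sivek \cite{BS-splice} show that the splice of two non-trivial knots in homology sphere instanton $L$-spaces is not an instanton $L$-space, when meridians are glued to longitudes. Li and Ye \cite{LY-II} compute $\Is$ for splices of knots in $S^3$ with twist knots.

Let $M$ be a rational homology solid torus. The slopes on $\partial M$ form a copy of $\Q P^1$, which we give its usual topology. Let $\Lcal(M)$ be the set of slopes $\alpha$ for which the Dehn filling $M(\alpha)$ is an instanton $L$-space, and let $\Lcal^\circ(M)$ be its interior. We answer Question~\ref{que:1} for arbitrary pieces and arbitrary gluing maps.

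\begin{thm}\label{thm:main}
Let $Y=M_1\cup M_2$, where $M_1$ and $M_2$ are irreducible rational homology solid tori with incompressible boundary. Then $Y$ is an instanton $L$-space if and only if
\begin{equation}\label{eq:cover}
\Lcal^\circ(M_1)\cup\Lcal^\circ(M_2)=\Q P^1 .
\end{equation}
\end{thm}

This would not follow from \cite{HRW} even if the Kronheimer--Mrowka conjecture were granted. That conjecture concerns characteristic zero, whereas the theorem of \cite{HRW} is proved over $\Z/2$. Having a gluing theorem on each side lets us compare the two notions.

\begin{cor}\label{cor:graph}
A graph manifold is an instanton $L$-space if and only if it is a Heegaard Floer $L$-space. If the two notions agree for hyperbolic rational homology spheres, then they agree for all rational homology spheres.
\end{cor}

By \cite{BC,HRRW}, a prime graph manifold rational homology sphere is therefore an instanton $L$-space exactly when its fundamental group is not left-orderable. We also obtain the instanton counterpart of a theorem of Boyer, Gordon and Hu \cite{BGH}.

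\begin{cor}\label{cor:branched}
No cyclic branched cover of a prime satellite knot $K\subset S^3$ is an instanton $L$-space. In particular, the reduced odd Khovanov homology of $K$ over $\Q$ has dimension greater than $\det(K)$.
\end{cor}

Our approach comes from the work of Bagherifard and Eftekhary \cite{BE} on degree-one maps. They express the rank of $\widehat{\mathrm{HF}}$ of a splice through the kernel and cokernel of a matrix, which is assembled from two exact triangles for each knot. Rather than computing these spaces, they locate tensor products of subspaces inside them, using the two filtrations of knot Floer homology, certain operators of square zero, and mirror images. We carry out this plan with bypass triangles in place of their triangles. Only part of the corresponding matrix is available to us, and we compensate by varying the slope which serves as the meridian.

The splicing formula is set up in Section~\ref{sec:splicing}. Section~\ref{sec:linear} contains the linear algebra attached to a single manifold with torus boundary. In Section~\ref{sec:filtration} we relate the filtrations of the two pieces to the homology of their union. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:proof}. From now on, an unqualified $L$-space is an instanton $L$-space.

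\section{Instanton homology and splicing knot complements}\label{sec:splicing}
For a balanced sutured manifold $(M,\gamma)$, let $\Hbb(M,\gamma)$ be the sutured instanton homology of $(-M,-\gamma)$ \cite{KM}. It is a finite dimensional complex vector space with a relative $\Z/2$ grading, which we call the parity. Maps between these spaces are defined up to non-zero scalars, and $\doteq$ denotes equality up to such a scalar. We use the following known properties.
\begin{enumerate}
\item[(H1)] $\Hbb(M,\gamma)\neq0$ if $(M,\gamma)$ is taut. It vanishes, by adjunction, if $\gamma$ is a single curve which bounds a disk in $M$ but not in $\partial M$ \cite[Theorem 7.12, Proposition 7.5]{KM}.
\item[(H2)] If $M\subset\mathrm{int}(M')$, a contact structure on $M'\setminus\mathrm{int}(M)$ with convex boundary divided by the sutures induces a homogeneous gluing map $\Hbb(M,\gamma)\to\Hbb(M',\gamma')$. Gluing maps are invariant under isotopy, respect composition, preserve contact classes, and are isomorphisms for invariant collars and contact $1$-handles. Disjoint unions correspond to graded tensor products \cite[Theorem 1.1, Section 6]{Li}. The contact class vanishes for overtwisted structures, and it generates the group $\C$ of the standard neighborhood of a Legendrian knot \cite{BS-contact}.
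\item[(H3)] The gluing maps of a bypass triangle form an exact triangle \cite{BS-trefoil}. If a curve $c\subset\partial N$ meets the sutures $\gamma_1$ twice, the map on $\Hbb(N,\gamma_1)$ given by a contact $2$-handle along $c$ lies in an exact triangle whose third term is $\Hbb(N,\gamma_0)$. Here $\gamma_0$ is obtained from $\gamma_1$ by the Dehn twist along $c$ which raises the framing of the cocore by one \cite{LY-diagram}, \cite[Section 4]{LY-I}.
\item[(H4)] Reversing the orientation of $M$ replaces $\Hbb(M,\gamma)$ by its dual, and the gluing maps of collars by their transposes \cite[Theorem 1.2, Section 6]{Li}.
\end{enumerate}

Let $M$ be an irreducible rational homology solid torus with rational longitude $\lambda$. Write $\Hbb_\alpha$ for the homology of $M$ with two sutures of slope $\alpha$. Fix a slope $\mu$, view $M$ as the complement of a knot in $M(\mu)$, and choose a framing $\nu$. We label the slope $\nu-t\mu$ by $t$, so that $\mu=\infty$, and we set $V=\Hbb_\mu$. The following is due to Li and Ye. See \cite[Section 2.2]{LY-I} for (1) and (3), \cite{LY-Euler} for (2), \cite[Proposition 4.1]{LY-I} for (4), and \cite{LY-diagram} for (5).

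\begin{prop}\label{prop:LY}
\begin{enumerate}
\item For $n\in\Z$, the gluing maps of basic slices form two exact triangles
\[
\Hbb_n\xrightarrow{\ \psi_\pm\ }\Hbb_{n+1}\xrightarrow{\ p_{\pm,n+1}\ }V\xrightarrow{\ q_{\pm,n}\ }\Hbb_n .
\]
They can be scaled so that $\psi_+\psi_-=\psi_-\psi_+$, $\ p_{\pm,n+1}\psi_\mp=p_{\pm,n}$ and $\psi_\mp q_{\pm,n}=q_{\pm,n+1}$.
\item The parities can be fixed so that $\psi_\pm,p_\pm$ are even and $q_\pm$ are odd. We have $|\chi(\Hbb_\alpha)|=|H_1(M(\alpha))|$ for $\alpha\neq\lambda$, and $\chi(\Hbb_\lambda)=0$. If $\mu\neq\lambda$ we arrange that $\chi(V)>0$, and then $\chi(\Hbb_n)=(n-\lambda)\chi(V)$.
\item If $\mu\neq\lambda$, these spaces have an Alexander grading, compatible with the parity, in which $\psi_\pm$ has degree $\mp\kappa$ and $p_{\pm,n+1}$ has degree $\mp\kappa(n-\lambda)$ for a constant $\kappa>0$.
\item If $n\neq\lambda$, there are $c_\pm\neq0$ such that $f=c_+p_++c_-p_-:\Hbb_{n+1}\to V$ satisfies
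\[\dim\Is(M(n))=\dim\Ker(f)+\dim\Coker(f).\]
\item If $\mu\neq\lambda$, then $\dim\Is(M(\mu))\leq\dim V$.
\end{enumerate}
\end{prop}

We drop the index $n$ when it is clear. The odd maps $d_\pm=p_{\pm,n}q_{\pm,n}:V\to V$ do not depend on $n$. We have $d_\pm^2=0$ and $p_{\pm,n}q_{\mp,n}=0$.

A dividing set $\Delta$ on a surface $\Sigma$ determines an $S^1$-invariant contact structure on $\Sigma\times S^1$ with vertical dividing curves on the boundary. We write $\Phi_\Delta$ for its gluing map. The basic slices which define $d_\pm$ combine to give the two universally tight layers with twisting $\pi$ \cite{Honda}. Thus $d_\pm\doteq\Phi_\Delta$, where $\Sigma$ is an annulus, the fiber is $\mu$, and $\Delta$ consists of one boundary-parallel arc at each end, cutting off two disks of the same sign.

Three dividing sets form a \emph{bypass triple} if they agree outside a disk $D$, where they are the three rotations of a diagram of three parallel chords. The next lemma is the instanton version of a relation of Honda, Kazez and Mati\'c \cite{HKM}.

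\begin{lem}\label{lem:triple}
The gluing maps of a bypass triple satisfy a linear relation with three non-zero coefficients.
\end{lem}
\begin{proof}
By (H2), the three maps have the form $v\mapsto\Phi(v\otimes\theta)$ for a single map $\Phi$, where $\theta$ is the contact class of the corresponding structure on $D\times S^1$. It is enough to find the relation among these classes. The solid torus $D\times S^1$ has six longitudinal sutures, so its homology has dimension at most $4$ by (H3). The classes $\theta(\Delta)$ of the five diagrams $\Delta$ with three chords therefore satisfy a non-trivial relation.

A diagram $\Delta'$ drawn outside $D$, with one chord cut open, gives a gluing map to $\C$. This map is non-zero on $\theta(\Delta)$ exactly when $\Delta\cup\Delta'$ is connected, since the result is overtwisted otherwise. Among the five diagrams, the pairs with connected union are the pair outside the triple and the pairs of distinct members of the triple. Applying the five maps shows that the relation involves only the triple, and that if one of its three coefficients vanishes then all of them do.
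\end{proof}

The following relation is established by another argument in \cite[Section 6]{LY-II}. We include a proof because we need to allow $\mu=\lambda$.

\begin{lem}\label{lem:commute}
For every slope $\mu$ we have $d_+d_-\doteq d_-d_+$.
\end{lem}
\begin{proof}
Consider an annulus with two radial dividing arcs, whose gluing map is the identity. Take a bypass arc which winds once around the core and meets the dividing set three times. There are two such arcs, exchanged by a half turn of the annulus. Both resulting triples contain the same twisted pair of radial arcs, whose gluing map we call $T$. The third member consists of two boundary-parallel arcs and the core circle. It represents $d_+d_-$ in one case and $d_-d_+$ in the other. By Lemma~\ref{lem:triple},
\[T=a+b\,d_+d_-=a'+b'\,d_-d_+\qquad\text{with } b,b'\neq0 .\]
We are done unless $V\neq0$ and $a\neq a'$. In that case $1=e\,d_+d_-+e'\,d_-d_+$ for some $e,e'\neq0$. Then $\Ker(d_+)=\Image(d_+)$, so $\chi(V)=0$ and $\mu=\lambda$. This proves the lemma for all other slopes.

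Let $\mu=\lambda$. A cyclic permutation of $d_+d_-=p_+q_+p_-q_-$ is the endomorphism $(q_-p_+)(q_+p_-)$ of $\Hbb_n$. When $n$ is taken as the meridian, the maps $p$ and $q$ exchange roles. So each bracket is a multiple of one of the maps $d_\pm$ for the slope $n$. The lemma holds for that slope, so the product is nilpotent. Thus $d_+d_-$ is nilpotent, and so is $d_-d_+$. The identity above gives $d_+d_-=e(d_+d_-)^2$ and $d_-d_+=e'(d_-d_+)^2$. Both maps therefore vanish, and $V=0$.
\end{proof}

Now let $Y=M_1\cup M_2$ be a rational homology sphere, where the $M_i$ are irreducible and may be solid tori. Choose a slope $\mu$ on the common torus, and framings $\nu^1,\nu^2$ such that $\nu^1$ is glued to $-\nu^2$. The slope $t$ of $M_1$ is then the slope $-t$ of $M_2$. If $M_i$ is a solid torus, we require that $\mu$ is not its meridian. Let $P$ be a pair of pants and set
\[X=M_1\cup(P\times S^1)\cup M_2,\]
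where the fiber is $\mu$ and two components of $\partial P$ are $\nu^1$ and $\nu^2$. We frame $X$ by the third component. Then $X$ is the complement of the connected sum of the two knots, and $Y=X(0)$. This description of a splice is also used in \cite{RR,BS-splice}. Objects attached to $M_i$ carry a superscript $i$, and those attached to $X$ carry none. If $\mu\neq\lambda^1,\lambda^2$, then $\lambda=\lambda^1+\lambda^2$.

Let $\Theta:V^1\otimes V^2\to V$ be the gluing map of the dividing set on $P$ which joins each pair of boundary components by one arc. The map $g$ below corresponds to Legendrian connected sum; compare the work of Ghosh and Zemke \cite{GZ}.

\begin{prop}\label{prop:splice}
\begin{enumerate}
\item $\Theta$ is an isomorphism.
\item For each sign there are $e,e'\neq0$ with $d_\pm\Theta=\Theta(e\,d_\pm\otimes1+e'\,1\otimes d_\pm)$.
\item For $m,n\in\Z$ there is a homogeneous map $g:\Hbb^1_m\otimes\Hbb^2_n\to\Hbb_{m+n-1}$ such that $p_\pm g\doteq\Theta(p_\pm\otimes p_\pm)$ for both signs.
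\end{enumerate}
\end{prop}
\begin{proof}
Let $W$ be a standard neighborhood of the zero section $L$ in $J^1(S^1)$, with contact form $dz-y\,dx$ and dividing set $\partial W\cap\{z=0\}$. Let $L_1$ and $L_2$ be the push-offs of $L$ in the two $z$ directions. The complement of their standard neighborhoods is $P\times S^1$, with the contact structure which defines $\Theta$. We obtain $X$ by replacing these neighborhoods with $M_1$ and $M_2$.

(1) Remove from $X$ a standard neighborhood of the Legendrian arc $\eta=\{x=z=0\}$, and call the result $(N,\gamma_1)$. What remains of the annulus $\{z=0\}$ is a disk $D$ separating $M_1$ from $M_2$. The top of the tube around $\eta$ lies in $R_+$ near its ends and in $R_-$ at its middle. So the sutures on the tube make one full twist relative to $\partial D$, in the left-handed direction in which the contact planes turn. Thus $\gamma_1$ is the image of $\partial D$ under a Dehn twist along a meridian of $\eta$, and $\gamma_0=\partial D$ in (H3). Since $\Hbb(N,\partial D)=0$ by (H1), the $2$-handle map $\Hbb(N,\gamma_1)\to V$ is an isomorphism.

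The curve $\gamma_1$ crosses $\partial D$ four times and meets each side of it in two parallel arcs. These arcs close up across $D$ either into two curves of slope $\mu$ or into one contractible curve. Make $D$ convex and cut along it. As $W$ is tight, the first possibility occurs on both sides, and the pieces are the $M_i$ with invariant collars. The disk $D$ has two dividing arcs. Hence $(N,\gamma_1)$ is obtained from these pieces by attaching a contact $1$-handle and then a bypass along an arc of $\partial D$. The third member of the bypass triangle corresponds to the other way of closing the arcs, so its suture is again isotopic to $\partial D$. The bypass map is therefore an isomorphism, and so is $\Theta$.

(2) The three arcs cut $P$ into two hexagons, one of each sign. Composing $\Theta$ with $d_\pm$ at a boundary component detaches the corresponding hexagon from that component and leaves a small disk behind. The three dividing sets obtained in this way form a bypass triple at the center of the hexagon. Apply Lemma~\ref{lem:triple}.

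(3) After changing the section of $P\times S^1$ we may assume $m=n=1$. Then $\Theta(p_\pm\otimes p_\pm)$ is the gluing map of the complement in $W$ of the stabilized link $S_\pm(L_1)\cup S_\pm(L_2)$. Let $\Lambda\subset J^1(S^1)$ be the link whose front has two strands, two crossings and no cusps. Let $g$ be the gluing map of the complement of $\Lambda$ in a standard solid torus. Then $p_\pm g$ is the gluing map of the complement in $W$ of the satellite of $S_\pm(L)$ with pattern $\Lambda$.

The front of this satellite is the $2$-copy of a zigzag, which has one crossing at each of its two pairs of cusps, together with the two crossings of $\Lambda$. Place the latter on the middle segment of the zigzag, so that the first component is on top elsewhere. Each of them cancels the neighboring cusp crossing by a Legendrian Reidemeister II move. What remains is a pair of disjoint nested zigzags, which is the front of $S_\pm(L_1)\cup S_\pm(L_2)$.

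The two contact structures on $P\times S^1$ are thus related by a diffeomorphism which fixes the boundary. Any such diffeomorphism is isotopic to a product of Dehn twists along boundary-parallel tori. Here every boundary component has a collar which is a basic slice, and a basic slice is determined up to isotopy by its relative Euler class \cite{Honda}. So these twists do not change the isotopy class of the contact structure, and the two gluing maps agree.
\end{proof}

From now on we identify $V$ with $V^1\otimes V^2$ using $\Theta$.

\section{Dehn filling and linear algebra}\label{sec:linear}
In this section we work with a single manifold $M$. The spaces
\[F_\pm(n)=\Image(p_{\pm,n})=\Ker(q_{\pm,n-1})\]
form two increasing filtrations of $V$. Set $B_\pm=\bigcap_nF_\pm(n)$ and $Z_\pm=\bigcup_nF_\pm(n)$. Then
\[\Image(d_\pm)\subset B_\pm\subset Z_\pm\subset\Ker(d_\pm).\]
Exactness gives $\dim F_+(n)=\dim F_-(n)$, so we may define $b(\mu)=\dim B_\pm$. For $\alpha\neq\lambda$, put
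\[\rho(\alpha)=\dim\Hbb_\alpha\,/\,|H_1(M(\alpha))|\geq1 .\]
Following \cite{RR}, we call $\alpha$ \emph{simple} if $\rho(\alpha)=1$, that is, if $\Hbb_\alpha$ has a single parity.

\begin{lem}\label{lem:torsion}
There is an odd isomorphism $V/Z_\pm\to B_\pm$. In particular, $b(\mu)=0$ if $\mu$ is simple.
\end{lem}
\begin{proof}
Let $\Mbb$ be the direct limit of the $\Hbb_n$ under $\psi_-$. The maps $\psi_+,p_+,q_+$ induce an exact triangle $\Mbb\to\Mbb\to V\to\Mbb$. The images of the $\Hbb_n$ in $\Mbb$ are nested and finite dimensional, so they equal a fixed subspace $I$ for $n\ll0$. We obtain an exact sequence
\[0\to V/Z_+\xrightarrow{\ q_+\ }I\xrightarrow{\ \psi_+\ }I\xrightarrow{\ p_+\ }B_+\to0 .\]
Since $\psi_+$ and $p_+$ are even and $q_+$ is odd, the claim follows by counting dimensions in each parity. The other sign is treated in the same way.
\end{proof}

Write $t_+=\max\{t,0\}$. By a \emph{monomial} in $u$ we mean an element $\psi_+^k\psi_-^lu$.

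\begin{lem}\label{lem:free}
Suppose that $\mu\neq\lambda$ and $b(\mu)=0$.
\begin{enumerate}
\item There are homogeneous elements $u_j\in\Hbb_{s_j+1}$ such that, for both signs and all $n$, the vectors $p_\pm u_j$ with $s_j<n$ form a basis of $F_\pm(n)$. The average of the $s_j$ is $\lambda$.
\item If the vectors $p_+w_j$ are linearly independent, then so are the monomials in the $w_j$.
\item For every integer $n\neq\lambda$ we have $\rho(n)\geq\rho(\mu)$ and $\dim\Is(M(n))\geq\rho(\mu)\,|H_1(M(n))|$.
\item If $\mu$ is simple, the even and odd parts of $\Hbb_n$ have dimensions $\sum_j(n-s_j)_+$ and $\sum_j(s_j-n)_+$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $B_\pm=0$ and $Z_\pm=V$. The map $p_\pm$ identifies $\Hbb_{s+1}/(\psi_+\Hbb_s+\psi_-\Hbb_s)$ with $F_\pm(s+1)/F_\pm(s)$. Choose the $u_j$ to lift bases of these quotients which are homogeneous for both gradings. The two bases $\{p_\pm u_j\}$ of $V$ have the same sum of Alexander gradings. By Proposition~\ref{prop:LY}(3), this says that $\sum_j(s_j-\lambda)=0$.

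(2) Since $Z_+=V$, the map $\psi_+$ is injective on $\Mbb$. A relation among the monomials gives a relation $\sum_jP_j(\psi_+)w_j=0$ in $\Mbb$, with polynomials $P_j$ which are not all zero. Cancel the largest common power of $\psi_+$ and apply $p_+$ to reach a contradiction.

(3) After reversing the orientation if necessary, we may assume $n>\lambda$. By (1) and (2), $\dim\Hbb_m\geq\sum_j(m-s_j)=(m-\lambda)\dim V$ for all $m$. Hence $\Hbb_n$ and the kernel of $f:\Hbb_{n+1}\to V$ both have dimension at least $(n-\lambda)\dim V$. This number equals $\rho(\mu)\,|H_1(M(n))|$.

(4) As $V$ is even, $\psi_\pm$ is injective on the even part of $\Hbb_{n-1}$, with cokernel $F_\pm(n)$ in the even part of $\Hbb_n$. For $n\ll0$ both maps are bijective on the even parts. They have different Alexander degrees, so the even parts vanish for such $n$. This gives the first dimension, and the second follows from $\chi(\Hbb_n)=\sum_j(n-s_j)$.
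\end{proof}

\begin{lem}\label{lem:Lspace}
Let $n\neq\lambda$, and define $\epsilon\in\Z/2$ by $(-1)^\epsilon\chi(\Hbb_n)>0$. Then $M(n)$ is an $L$-space if and only if $\Ker(f)$ has parity $\epsilon$ and $\Coker(f)$ has parity $\epsilon+1$. In this case:
\begin{enumerate}
\item[(a)] $F_+(n)\cap F_-(n)$ has parity $\epsilon$.
\item[(b)] Every element of $V$ of parity $\epsilon$ lies in $F_+(n+1)+F_-(n+1)$.
\item[(c)] $F_\pm(n-1)/\Image(d_\pm)$ has parity $\epsilon$.
\item[(d)] An even map $\Psi:V\to V$ which kills $Z_++Z_-$ and has image in $B_+\cap B_-$ is zero. In particular, $d_+d_-=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The first claim holds because $\chi(\Ker f)-\chi(\Coker f)=\chi(\Hbb_n)=\pm|H_1(M(n))|$, and (b) follows from it. For (a), let $v=p_+u=p_-u'$ be non-zero, with $u,u'\in\Hbb_n$ of the same parity as $v$. Then $w=c_-\psi_-u-c_+\psi_+u'$ lies in $\Ker(f)$, and $p_+w=c_-v\neq0$. For (c), let $v=p_+u$ with $u\in\Hbb_{n-1}$ homogeneous. Then $\psi_+\psi_-u$ lies in $\Ker(f)$. If it is zero, then $\psi_-u\in\Image(q_+)$ and hence $v\in\Image(d_+)$. Finally, a map $\Psi$ as in (d) vanishes in parity $\epsilon+1$ by (a) and in parity $\epsilon$ by (b). By Lemma~\ref{lem:commute}, $d_+d_-$ is such a map.
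\end{proof}

We now let the meridian vary. A \emph{Farey interval} is a closed arc of $\Q P^1$ whose ends have distance one. It contains a unique slope at distance one from both ends. This slope is its \emph{mediant}, and cuts it into two \emph{halves}. Taking the mediant as $\mu$, the interval becomes $J=[n+1,\infty]\cup[-\infty,n]$. We call $\psi_\pm:\Hbb_n\to\Hbb_{n+1}$ the \emph{maps of $J$}, and write $r(J)$ for their common rank. Up to order, the maps of the halves $J'=[n+1,\infty]$ and $J''=[-\infty,n]$ are
\begin{equation}\label{eq:halves}
q_{\pm,n+1}=\psi_\mp\,q_{\pm,n}\qquad\text{and}\qquad p_{\pm,n}=p_{\pm,n+1}\,\psi_\mp .
\end{equation}
So $r$ does not increase on passing to a half. Moreover, $r(J')=\dim V/F_\pm(n+2)$ and $r(J'')=\dim F_\pm(n)$. By Lemma~\ref{lem:torsion}, we conclude that $r(J)\geq b(\alpha)$ whenever $\alpha$ is an end of $J$, with equality for all sufficiently small $J$ ending at $\alpha$. In particular, if $r(J)=0$ then $b$ vanishes on all of $J$.

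\begin{lem}\label{lem:nested}
Let $J_0\supset J_1\supset\cdots$ be Farey intervals, each a half of the previous one, such that neither end is eventually constant. If $b$ vanishes at the mediant of $J_k$ for infinitely many $k$, then $r(J_k)=0$ for large $k$.
\end{lem}
\begin{proof}
We may assume that $r(J_k)=r$ for all $k$. Consider the following conditions on the maps of an interval $J$:
\[(\mathrm{K})\quad\Ker(\psi_+)+\Ker(\psi_-)=\Hbb_n,\qquad\qquad(\mathrm{I})\quad\Image(\psi_+)\cap\Image(\psi_-)=0 .\]
By Equation~\ref{eq:halves}, the maps of $J'$ have images $\psi_\mp(\Ker\psi_\pm)$. So $r(J')=r(J)$ if and only if $J$ satisfies (K). In that case the pair of images is unchanged, and (I) holds for $J$ exactly when it holds for $J'$. Similarly, the maps of $J''$ have kernels $\psi_\mp^{-1}(\Image\psi_\pm)$. So $r(J'')=r(J)$ if and only if $J$ satisfies (I), and in that case (K) holds for $J$ exactly when it holds for $J''$.

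Both kinds of halves occur infinitely often, so every $J_k$ satisfies both conditions. At the mediant of $J_k$, condition (K) gives $\Image(d_+)=p_{+,n+1}(\Image\psi_-)$. By (I), this space has dimension $r$. Thus $b\geq r$ at every mediant, and $r=0$.
\end{proof}

\begin{lem}\label{lem:slopes}
Suppose that $\partial M$ is incompressible.
\begin{enumerate}
\item $b(\lambda)>0$.
\item If $r(J)=0$, then $\rho$ is constant on $J$.
\item $\Lcal^\circ(M)$ is the set of simple slopes. A slope other than $\lambda$ belongs to it as soon as a punctured neighborhood of that slope lies in $\Lcal(M)$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{lem:free}(3), $\rho$ takes the same value at two slopes of distance one, provided that neither is $\lambda$ and $b$ vanishes at both. Suppose $b(\lambda)=0$ and take $\mu=\lambda$. For large $n$ we have $r([n,\infty])=0$, so $b(n)=0$ and $\rho(n)$ is independent of $n$. But $|H_1(M(n))|$ is constant, while $\dim\Hbb_{n+1}=\dim\Hbb_n+\dim V$, and $V\neq0$ by (H1). This contradiction proves (1). Any two slopes in $J$ are joined within $J$ by steps of distance one, so (2) follows.

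If $\mu$ is simple, then $r$ vanishes on small intervals on both sides of $\mu$. All slopes in these intervals are simple by (2), and lie in $\Lcal(M)$ by Proposition~\ref{prop:LY}(5).

Conversely, let $\mu\neq\lambda$ and suppose that $M(n)$ is an $L$-space whenever $|n|$ is large. We apply Lemma~\ref{lem:Lspace} with $\epsilon=0$ for $n\gg0$ and with $\epsilon=1$ for $n\ll0$. By (c), $B_\pm/\Image(d_\pm)$ is both even and odd. So $B_\pm=\Image(d_\pm)$, and $Z_\pm=\Ker(d_\pm)$ by Lemma~\ref{lem:torsion}. By (d) we then have $B_++B_-\subset Z_+\cap Z_-$, and the latter space is even by (a) for $n\gg0$. By (b) for $n\ll0$, the odd part of $V$ lies in $B_++B_-$. Hence $V$ is even.
\end{proof}

\section{Splicing and the two filtrations}\label{sec:filtration}
We return to $Y=M_1\cup M_2=X(0)$. For each sign, Proposition~\ref{prop:splice}(3) gives
\begin{equation}\label{eq:F}
F^1_\pm(m)\otimes F^2_\pm(n)\subset F_\pm(m+n-1),
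\end{equation}
and therefore
\begin{equation}\label{eq:BZ}
Z^1_\pm\otimes Z^2_\pm\subset Z_\pm\qquad\text{and}\qquad B^1_\pm\otimes Z^2_\pm+Z^1_\pm\otimes B^2_\pm\subset B_\pm .
\end{equation}

\begin{prop}\label{prop:hook}
If $Y$ is an $L$-space, then for every slope $\mu$ either $b^1(\mu)=0$ or $b^2(\mu)=0$.
\end{prop}
\begin{proof}
Suppose that both numbers are positive. By Lemma~\ref{lem:Lspace}(d), $d_+d_-=0$ on $V$. By Lemma~\ref{lem:commute}, some non-zero homogeneous $z\in V^2$ is killed by both $d_+$ and $d_-$. Applying Proposition~\ref{prop:splice}(2) to $V^1\otimes z$ shows that $d_+d_-=d_-d_+=0$ on $V^1$. The same holds on $V^2$. Let us call $M_i$ \emph{long} for a given sign if $B^i_\pm\neq\Image(d_\pm)$. If $M_i$ is not long for that sign, then $d_\pm\neq0$ on $V^i$.

\smallskip
\textbf{(Step I)} \emph{We have $d_+\otimes d_-=0$ and $d_-\otimes d_+=0$.}
Let $\Psi=d_+\otimes d_-$. Proposition~\ref{prop:splice}(2) and the vanishing just proved give
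\[\Psi\doteq d_+\circ(1\otimes d_-)\doteq(1\otimes d_-)\circ d_+\doteq d_-\circ(d_+\otimes1)\doteq(d_+\otimes1)\circ d_- .\]
So the image of $\Psi$ lies in $B_+\cap B_-$, and $\Psi$ kills $Z_++Z_-$. By Lemma~\ref{lem:Lspace}(d), $\Psi=0$. The other map is treated in the same way.

\smallskip
\textbf{(Step II)} \emph{For each sign, $M_1$ and $M_2$ are not both long.}
Suppose they are, and drop the sign from the notation. Since $Y$ is a rational homology sphere, we may assume that $\mu\neq\lambda^2$. Then $\chi(Z^2/B^2)=\chi(V^2)\neq0$, so $Z^2\neq B^2$.

The homology of $(V,d)$ is the tensor product of the homologies of $(V^1,d)$ and $(V^2,d)$. By Equation~\ref{eq:BZ}, $B/\Image(d)$ thus contains $(B^1/\Image d)\otimes(Z^2/\Image d)$. Lemma~\ref{lem:Lspace}(c) now shows that $Z^2/\Image d$ has a single parity.

We apply the same argument to the $L$-space $-Y$. By (H4), this replaces $V^i$ by its dual, $d$ by its transpose, and $B^i,Z^i$ by the annihilators of $Z^i,B^i$. By Lemma~\ref{lem:torsion}, $\Ker d/Z^i$ is isomorphic to $B^i/\Image d$ with its parity reversed. So $-M_1$ is long, and we conclude that $\Ker d/B^2$ has a single parity. Hence the three non-zero spaces $B^2/\Image d$, $\ Z^2/B^2$ and $\Ker d/Z^2$ all have the same parity. This is impossible, since the first and the last have opposite parities.

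\smallskip
\textbf{(Step III)}
By Step II, after possibly exchanging the two pieces, $M_2$ is not long for the sign $+$. By Step I, $d_-=0$ on $V^1$, so $M_1$ is long for the sign $-$. Then $M_2$ is not long for the sign $-$ either, and $d_+=0$ on $V^1$. Thus $d_\pm\doteq1\otimes d_\pm$ on $V$, while $B^2_\pm=\Image(d_\pm)$ and $Z^2_\pm=\Ker(d_\pm)$. Equation~\ref{eq:BZ} gives
\[B_+\supset V^1\otimes B^2_++B^1_+\otimes Z^2_+\qquad\text{and}\qquad Z_+\supset V^1\otimes B^2_++Z^1_+\otimes Z^2_+ .\]
By Lemma~\ref{lem:torsion}, the dimensions of the two left-hand sides add up to $\dim V$, and so do those of the two right-hand sides. Both inclusions are therefore equalities.

Choose an odd map $\partial:V^1\to V^1$ with kernel $Z^1_+$ and image $B^1_+$. Then $\Psi=\partial\otimes d_-$ is even and non-zero. Its image $B^1_+\otimes B^2_-$ lies in $\Image(d_-)\subset B_-$. It also lies in $B_+$, because $B^2_-\subset Z^2_+$. Moreover, $\Psi$ kills $Z_-\subset V^1\otimes\Ker(d_-)$, and it kills $Z_+$ by the description above. This contradicts Lemma~\ref{lem:Lspace}(d).
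\end{proof}

When $\mu$ is simple for both pieces, we can determine $f$ up to scalars. It is convenient to record the answer on the nodal cubic $C$ obtained from $\mathbb{P}^1$ by identifying $0$ with $\infty$. This choice is suggested by mirror symmetry for the punctured torus \cite{LP}. For a coherent sheaf $Q$ of positive rank on $C$, set $\sigma(Q)=\chi(Q)/\rank(Q)$.

Suppose that $\mu$ is simple for $M$, and fix elements $u_j$ as in Lemma~\ref{lem:free}. For a function $c:\Z\to\C^*$, we define a vector bundle $E_c$ on $C$ by gluing two fibers of $\bigoplus_j\mathcal{O}(-s_j)$. Both fibers are identified with $V$. The $j$-th standard basis vector is sent to $p_+u_j$ at $0$, and to $c(s_j)\,p_-u_j$ at $\infty$. By Lemma~\ref{lem:free}(1), $\sigma(E_c)=-\lambda$.

\begin{prop}\label{prop:bundle}
Suppose that $\mu$ is simple for $M_1$ and $M_2$, and that $\lambda^1+\lambda^2<0$. There is a function $e:\Z\to\C^*$ with the following property. If $c(s)\,c'(-s)=e(s)$ for all $s$, then $Y$ is an $L$-space if and only if $H^1(C,E^1_c\otimes E^2_{c'})=0$.
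\end{prop}
\begin{proof}
The slope $\mu$ is simple for $X$, because $V=V^1\otimes V^2$ has a single parity. Set
\[s_{jk}=s^1_j+s^2_k,\qquad w_{jk}=g(u^1_j\otimes u^2_k)\in\Hbb_{s_{jk}+1},\qquad v^\pm_{jk}=p_\pm u^1_j\otimes p_\pm u^2_k .\]
Then $p_\pm w_{jk}\doteq v^\pm_{jk}$, with scalars which depend only on the sign and on $s^1_j,s^2_k$. By Equation~\ref{eq:F}, $\dim F_+(n)$ is at least the number of pairs with $s_{jk}<n$. The $s_{jk}$ have average $\lambda^1+\lambda^2=\lambda$, as do the integers which Lemma~\ref{lem:free}(1) attaches to $X$. The two lists of integers therefore agree.

By Lemma~\ref{lem:free}(2) and (4), the even part of $\Hbb_1$ has a basis of monomials in the $w_{jk}$, and the odd part has dimension $\sum(s_{jk}-1)_+$. Thus the image of $f:\Hbb_1\to V$ is spanned by the vectors
\[v^+_{jk},\ v^-_{jk}\quad\text{for }s_{jk}<0,\qquad\text{and}\qquad v^+_{jk}-e(s^1_j)\,v^-_{jk}\quad\text{for }s_{jk}=0,\]
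for suitable non-zero constants $e(s)$. We have $\epsilon=0$ in Lemma~\ref{lem:Lspace}. So $Y$ is an $L$-space exactly when $f$ is surjective and $\sum(s_{jk}-1)_+=0$.

On the other hand, $E=E^1_c\otimes E^2_{c'}$ pulls back to $\widetilde E=\bigoplus\mathcal{O}(-s_{jk})$, and there is an exact sequence
\[H^0(\mathbb{P}^1,\widetilde E)\to V\to H^1(C,E)\to H^1(\mathbb{P}^1,\widetilde E)\to0 .\]
The first map is the difference of the values at $0$ and $\infty$, so it has the same image as $f$. The last group has dimension $\sum(s_{jk}-1)_+$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
Throughout this section, $M_1$ and $M_2$ are as in Theorem~\ref{thm:main}, and we identify the slopes on their boundaries.

\begin{lem}\label{lem:cover}
Suppose that $\Q P^1=U^1\cup U^2$ and that $b^i$ vanishes on $U^i$. Then $\Q P^1$ can be cut into finitely many Farey intervals $J$, each carrying a label $i\in\{1,2\}$ such that $r^i(J)=0$ and an end of $J$ lies in $U^i$. Moreover, each of the two open arcs between $\lambda^1$ and $\lambda^2$ contains a common end of two intervals with different labels.
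\end{lem}
\begin{proof}
Start with two complementary Farey intervals, and repeatedly halve those which admit no label. If this process does not stop, there is an infinite sequence of unlabeled intervals $J_k$, each a half of the previous one. If an end $\alpha\in U^i$ is eventually constant, then $r^i(J_k)=b^i(\alpha)=0$ for large $k$. Otherwise infinitely many of the mediants lie in the same set $U^i$, and $r^i(J_k)=0$ for large $k$ by Lemma~\ref{lem:nested}. In both cases some $J_k$ admits a label, a contradiction. By Lemma~\ref{lem:slopes}(1), no interval labeled $i$ contains $\lambda^i$. This gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let us first assume that $Y$ is an $L$-space. By Proposition~\ref{prop:hook}, Lemma~\ref{lem:cover} applies to the sets $U^i=\{\alpha\mid b^i(\alpha)=0\}$. Let $\mu$ be a common end of two intervals with different labels. Then $b^1(\mu)=b^2(\mu)=0$, so $\mu\neq\lambda^1,\lambda^2$. Equation~\ref{eq:BZ} gives $Z_\pm=V$, and hence $b(\mu)=0$ for $X$. Applying Lemma~\ref{lem:free}(3) to $X$, we find
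\[1=\frac{\dim\Is(Y)}{|H_1(Y)|}\geq\rho(\mu)=\rho^1(\mu)\,\rho^2(\mu).\]
So $\mu$ is simple for both pieces. By Lemma~\ref{lem:slopes}(2), $\rho^i$ is constant along each maximal run of intervals labeled $i$. Such a run ends at a slope $\mu$ as above, so the constant is $1$. Every slope is thus simple for one of the pieces, and Equation~\ref{eq:cover} follows from Lemma~\ref{lem:slopes}(3).

Conversely, let us assume that Equation~\ref{eq:cover} holds. Then the rational longitudes are different slopes, so $Y$ is a rational homology sphere. Apply Lemma~\ref{lem:cover} to $U^i=\Lcal^\circ(M_i)$. By Lemma~\ref{lem:slopes}, an interval labeled $i$ consists of simple slopes for $M_i$. So each of the two arcs between the rational longitudes contains a slope which is simple for both pieces. Take one of these slopes as $\mu$. After reversing the orientation of $Y$ if necessary, we have $\lambda^1+\lambda^2<0$. In the coordinates of $M_1$, the other slope lies in the interval $(\lambda^1,-\lambda^2)$, and it is interior to both sets of $L$-space slopes. We can therefore choose rational numbers
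\[\lambda^1<t_1<t_2<-\lambda^2\]
such that $M_1(t_1)$ and $M_2(-t_2)$ are $L$-spaces. Choose $c,c'$ as in Proposition~\ref{prop:bundle}, and write $E^1=E^1_c$ and $E^2=E^2_{c'}$.

The filling $M_1(t_1)$ is the union of $M_1$ and a solid torus with rational longitude $-t_1$. Similarly, $M_2(-t_2)$ is the union of $M_2$ and a solid torus with rational longitude $t_2$. Every slope on a solid torus other than its meridian is simple, by induction on the bypass triangle from the case of a longitude. So Proposition~\ref{prop:bundle} applies to both fillings. We keep the functions $c$ and $c'$, and choose the functions for the solid tori accordingly. This gives vector bundles $S_1,S_2$ on $C$ with
\[\sigma(S_1)=t_1,\qquad\sigma(S_2)=-t_2,\qquad H^1(C,E^1\otimes S_1)=H^1(C,E^2\otimes S_2)=0 .\]

Suppose that $Y$ is not an $L$-space, so that $H^1(C,E^1\otimes E^2)\neq0$. The dualizing sheaf of $C$ is trivial, so Serre duality gives a non-zero homomorphism $E^1\to(E^2)^*$. Its image $Q$ is a torsion-free sheaf of positive rank. As $Q$ is a quotient of $E^1$, we have $H^1(C,Q\otimes S_1)=0$. By Riemann--Roch, $\sigma(Q)+t_1\geq0$. As $Q$ is a subsheaf of $(E^2)^*$ and $H^0(C,(E^2)^*\otimes S_2^*)=0$, we have $H^0(C,Q\otimes S_2^*)=0$. Hence $\sigma(Q)+t_2\leq0$. Together these give $t_2\leq t_1$, a contradiction.
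\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:graph}]
In both theories, a connected sum is an $L$-space exactly when its summands are. By geometrization, it is enough to treat rational homology spheres $Y$ which are cut by incompressible tori into $k$ Seifert fibered or hyperbolic pieces. For the first statement there are no hyperbolic pieces. We use induction on $k$. For $k=1$, the hyperbolic case is the hypothesis of the second statement. In the Seifert fibered case $\Is(Y;\C)\cong\widehat{\mathrm{HF}}(Y;\C)$ by \cite{ABDS}, and the dimension of $\widehat{\mathrm{HF}}(Y)$ does not depend on the field \cite{Nemethi,BGW}.

For $k>1$, write $Y=M_1\cup M_2$ by cutting along one of the tori. For all but finitely many filling slopes, the outermost piece of $M_i$ remains hyperbolic or Seifert fibered. Its remaining boundary is incompressible unless it becomes a solid torus. In that case we obtain a filling of the next piece, along a slope which depends injectively on the first one, and we repeat the argument. So the inductive hypothesis applies to all but finitely many fillings of $M_i$. The sets of $L$-space slopes of $M_i$ in the two theories thus differ in finitely many points.

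In each theory, a slope other than the rational longitude is interior to this set as soon as the set contains a punctured neighborhood of it. For instantons this is Lemma~\ref{lem:slopes}(3). For Heegaard Floer homology it holds because the set is either closed or the complement of the rational longitude \cite{RR}. The two interiors therefore agree. Finally, by \cite{HRW}, $Y$ is a Heegaard Floer $L$-space exactly when the Heegaard Floer version of Equation~\ref{eq:cover} holds. The corollary now follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:branched}]
We adapt the slope detection argument of \cite{BC,BGH}. Suppose that a cyclic branched cover $Y$ of $K$ is an $L$-space. The preimage of a companion torus cuts $Y$ into a branched cover of the solid torus and some copies of a cyclic cover $M$ of the companion exterior. Since $K$ is prime, the equivariant sphere and loop theorems show that all these pieces are irreducible with incompressible boundary.

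Let $\tilde\mu\subset\partial M$ be the lift of the meridian of the companion. The core of the filling $M(\tilde\mu)$ is a non-trivial null-homologous knot. By \cite{LY-enhanced}, a null-homologous knot in an $L$-space is trivial if its instanton knot homology has the same dimension as $\Is$ of the ambient manifold. So $\tilde\mu$ is not simple for $M$. By Theorem~\ref{thm:main}, it is an interior $L$-space slope for the complement of $M$ in $Y$.

Let $N$ be the twisted $I$-bundle over the Klein bottle. Every slope of $N$ except its rational longitude lies in $\Lcal(N)$, by \cite{BGW} and Corollary~\ref{cor:graph}. Replace one copy of $M$ by $N$, gluing the rational longitude to $\tilde\mu$. By Theorem~\ref{thm:main}, the result is again an $L$-space. Repeat this for every copy of $M$. In the final manifold, the preimage of a meridian disk of the solid torus is a surface bounded by the curves $\tilde\mu$, and these curves are rationally null-homologous in the copies of $N$. So the first Betti number is positive, a contradiction.

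The last statement follows from Scaduto's spectral sequence from reduced odd Khovanov homology to $\Is$ of the branched double cover \cite{Scaduto}.
\end{proof}

Unlike the pairing theorem of \cite{HRW}, the arguments above do not compute the dimension of the Floer homology of an arbitrary union along a torus. They decide exactly when this dimension is minimal.

\begin{thebibliography}{99}
\bibitem{ABDS} A. Alfieri, J. A. Baldwin, I. Dai and S. Sivek, \emph{Instanton Floer homology of almost-rational plumbings}, Geom. Topol. 26 (2022).
\bibitem{BE} N. Bagherifard and E. Eftekhary, \emph{Heegaard Floer homology, degree-one maps and splicing knot complements}, arXiv preprint (2018).
\bibitem{BS-contact} J. A. Baldwin and S. Sivek, \emph{Instanton Floer homology and contact structures}, Selecta Math. 22 (2016).
\bibitem{BS-trefoil} J. A. Baldwin and S. Sivek, \emph{Khovanov homology detects the trefoils}, Duke Math. J. 171 (2022).
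\bibitem{BS-splice} J. A. Baldwin and S. Sivek, \emph{Instanton $L$-spaces and splicing}, arXiv:2103.08087.
\bibitem{BC} S. Boyer and A. Clay, \emph{Foliations, orders, representations, $L$-spaces and graph manifolds}, Adv. Math. 310 (2017).
\bibitem{BGH} S. Boyer, C. McA. Gordon and Y. Hu, \emph{Slope detection and toroidal $3$-manifolds}, arXiv:2106.14378.
\bibitem{BGW} S. Boyer, C. McA. Gordon and L. Watson, \emph{On $L$-spaces and left-orderable fundamental groups}, Math. Ann. 356 (2013).
\bibitem{GZ} S. Ghosh and I. Zemke, \emph{Connected sums and directed systems in knot Floer homologies}, arXiv:2303.06491.
\bibitem{HRRW} J. Hanselman, J. Rasmussen, S. D. Rasmussen and L. Watson, \emph{$L$-spaces, taut foliations, and graph manifolds}, Compos. Math. 156 (2020).
\bibitem{HRW} J. Hanselman, J. Rasmussen and L. Watson, \emph{Bordered Floer homology for manifolds with torus boundary via immersed curves}, J. Amer. Math. Soc. 37 (2024).
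\bibitem{Honda} K. Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000).
\bibitem{HKM} K. Honda, W. Kazez and G. Mati\'c, \emph{Contact structures, sutured Floer homology and TQFT}, arXiv:0807.2431.
\bibitem{KM} P. Kronheimer and T. Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. 84 (2010).
\bibitem{LP} Y. Lekili and T. Perutz, \emph{Arithmetic mirror symmetry for the $2$-torus}, arXiv:1211.4632.
\bibitem{Li} Z. Li, \emph{Gluing maps and cobordism maps for sutured monopole Floer homology}, arXiv:1810.13071.
\bibitem{LY-diagram} Z. Li and F. Ye, \emph{Instanton Floer homology, sutures, and Heegaard diagrams}, J. Topol. 15 (2022).
\bibitem{LY-Euler} Z. Li and F. Ye, \emph{Instanton Floer homology, sutures, and Euler characteristics}, arXiv:2101.05169.
\bibitem{LY-enhanced} Z. Li and F. Ye, \emph{An enhanced Euler characteristic of sutured instanton homology}, arXiv:2107.10490.
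\bibitem{LY-I} Z. Li and F. Ye, \emph{Knot surgery formulae for instanton Floer homology I: the main theorem}, arXiv:2206.10077.
\bibitem{LY-II} Z. Li and F. Ye, \emph{Knot surgery formulae for instanton Floer homology II: applications}, arXiv:2209.11018.
\bibitem{LPZ} T. Lidman, J. Pinz\'on-Caicedo and R. Zentner, \emph{Toroidal integer homology three-spheres have irreducible $SU(2)$-representations}, arXiv:2101.02621.
\bibitem{Nemethi} A. N\'emethi, \emph{On the Ozsv\'ath--Szab\'o invariant of negative definite plumbed $3$-manifolds}, Geom. Topol. 9 (2005).
\bibitem{RR} J. Rasmussen and S. D. Rasmussen, \emph{Floer simple manifolds and $L$-space intervals}, Adv. Math. 322 (2017).
\bibitem{Scaduto} C. Scaduto, \emph{Instantons and odd Khovanov homology}, J. Topol. 8 (2015).
\end{thebibliography}

\end{document}
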